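\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{example}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{{\mathbb C}}
\newcommand{\qq}{{\mathbb Q}}
\newcommand{\zz}{{\mathbb Z}}
\newcommand{\pp}{{\mathbb P}}
\newcommand{\aaa}{{\mathbb A}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\bX}{{\mathbf X}}
\newcommand{\bY}{{\mathbf Y}}
\newcommand{\bW}{{\mathbf W}}
\newcommand{\ba}{{\mathbf a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\sN}{{\mathsf N}}
\newcommand{\sR}{{\mathsf R}}
\newcommand{\sS}{{\mathsf S}}
\newcommand{\sF}{{\mathsf F}}
\newcommand{\sM}{{\mathsf M}}
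\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ell}{Ell}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\cd}{cd}

\title[Symplectic quotient stacks and GW theory]{Symplectic quotient stacks and Gromov-Witten theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be any finite subgroup of $Sp(V)$. We study the equivariant Gromov-Witten theory of $[V/G]$ as a function of the parameters attached to symplectic reflections. We prove that in every genus it is a rational function on an algebraic torus, which covers the K\"ahler torus of a $\qq$-factorial terminalization of $V/G$. Neither a symplectic resolution nor a Hamiltonian torus action is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

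\subsection{Background}
For the symplectic resolutions treated by Braverman-Maulik-Okounkov \cite{BMO}, Maulik-Okounkov \cite{MO} and McBreen-Shenfeld \cite{MS}, quantum multiplication by a divisor is a rational function on the K\"ahler torus. The monodromy conjecture of \cite{BMO} concerns the resulting connection. Jiang-Tseng \cite{JT} studied hypertoric Deligne-Mumford stacks from this point of view, and proposed that the conjecture holds for symplectic Deligne-Mumford stacks in general.

Stacks present a new difficulty. The degree two part of Chen-Ruan cohomology contains twisted sectors, for which there is no divisor equation. In these directions the invariants are only formal power series, and nothing in their definition makes them periodic. So the torus on which the quantum connection should live is not known to exist.

The basic case is the quotient stack $[V/G]$, which is the local model of every symplectic orbifold. If $V/G$ has a symplectic resolution, periodicity is predicted by the crepant resolution conjecture of Ruan and Bryan-Graber \cite{BG}. It is known for surface singularities of type $A$ \cite{BGP}, \cite{CCIT}, \cite{Zhou} and type $D$ \cite{Hu}, \cite{BM}, and for symmetric products of $\cc^2$ \cite{BG}, \cite{PT}. These proofs rest on explicit formulas. Most symplectic quotients have no symplectic resolution, see \cite{GK}, \cite{BST}. In this paper we prove periodicity and rationality for all $G$ and in all genera.

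\subsection{Symplectic quotient stacks}
Let $V$ be a symplectic vector space of dimension $2n$ and $G\subset Sp(V)$ a finite group. Put $\cX=[V/G]$ and $X=V/G$. The group $\cc^\times$ acts by scalars, with equivariant parameter $\lambda$. The equivariant Chen-Ruan cohomology $H$ of $\cX$ has a basis $e_g$ indexed by conjugacy classes. The age of $g$ is
$$r(g)=\tfrac12\codim V^g .$$
The elements of age one are the {\em symplectic reflections}. Let $s_1,\dots,s_\rho$ represent their conjugacy classes, and write $u=\sum u_ie_{s_i}$.

Let $\pi:Y\to X$ be a projective $\qq$-factorial terminalization \cite{BCHM}. It is usually singular. By \cite{IR} it has one exceptional divisor $E_i$ for each $s_i$. Choose $n_i>0$ such that $n_iE_i$ is Cartier, put $L_i=\cO(n_iE_i)$, and let
$$T=\Big(\bigoplus_i\zz L_i\Big)\otimes\cc^\times ,$$
with coordinates $q_1,\dots,q_\rho$. This is a finite cover of $\mathrm{Pic}(Y)\otimes\cc^\times$.

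\subsection{Gromov-Witten classes}
Let $\Omega_{\mathsf g,l}:H^{\otimes l}\to H^*(\overline{\cM}_{\mathsf g,l})[\lambda^{\pm1}]$ be the equivariant Gromov-Witten classes of $\cX$ \cite{CR}, \cite{AGV}. They are the push-forwards of the Hurwitz-Hodge Euler classes of $V$ from the spaces of admissible $G$-covers. With $f_k$ the map forgetting $k$ points, put
$$\Omega^u_{\mathsf g,l}(\gamma_1,\dots,\gamma_l)=\sum_{k\ge0}\frac1{k!}\,f_{k*}\,\Omega_{\mathsf g,l+k}(\gamma_1,\dots,\gamma_l,u,\dots,u).$$
The case $(\mathsf g,l)=(0,3)$ defines the quantum product $\star_u$.

\begin{thm}\label{main}
There are a point $q_0\in T$ and a linear isomorphism $\mathsf c:\cc^\rho\to\mathrm{Lie}\,T$ with the following property. Whenever $2\mathsf g-2+l>0$, the series $\Omega^u_{\mathsf g,l}$ is the Taylor expansion of a rational function of
$$q=q_0\exp\mathsf c(u)\in T .$$
\end{thm}

In particular these series converge, extend meromorphically to $\cc^\rho$, and are periodic for a single lattice of rank $\rho$. The quantum connection of $\cX$ in the directions $e_{s_i}$ is therefore an algebraic connection on a Zariski open subset of $T$.

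\subsection{Arcs and the terminalization}
The terminalization $Y$ need not be an orbifold, so we cannot compare $\cX$ with Gromov-Witten invariants of $Y$. We compare cycles on spaces of maps to $X$. In \S\ref{sec:sections} we push virtual classes forward to these spaces. The result is governed by two kinds of local multiplicities: power series $x_1(u),\dots,x_\rho(u)$, which play the role of a mirror map, and an invertible matrix $\Theta(u)\in\mathrm{End}(H)[[u]]$. The heart of the paper is the following result.

\begin{thm}\label{main2}
For suitable $q_0$ and $\mathsf c$, the series $x_j(u)$ and the entries of $\Theta(u)$ are Laurent polynomials in $q=q_0\exp\mathsf c(u)$.
\end{thm}

Theorem \ref{main2} replaces the divisor equation. To prove it we degenerate the source to a nodal curve, which gives a differential equation for $\Theta$. We then solve the same equation by deforming $Y$ and weighting maps by $q^{\deg}$. Intersection cohomology on $Y$ shows that this produces a square matrix of solutions.

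Theorem \ref{main} follows because, after conjugation by $\Theta$, the quantum product and the shift operator are rational in $x$.

\begin{rmk}
\hfill
\begin{enumerate}
\item The theorems apply to groups acting irreducibly on $V$, such as the exceptional symplectic reflection groups $W(R)$, $W(S_1)$ and $W(U)$. These commute with no Hamiltonian torus and admit no projective symplectic resolution \cite{BST}.
\item Several tools are borrowed. The use of Poisson deformations and shift operators comes from \cite{BMO}. Twisted arcs come from Denef-Loeser \cite{DL}. Lemma \ref{local} is a variant of the Drinfeld-Grinberg-Kazhdan theorem \cite{Dr}. Lemma \ref{perv} adapts the theory of semismall maps \cite{dCM}. Lemma \ref{rank} follows the idea of Kaledin's McKay correspondence \cite{Ka1}.
\end{enumerate}
\end{rmk}

\subsection{Further studies}
Theorem \ref{main} provides the monodromy representation that appears in the monodromy conjecture for $[V/G]$. We do not identify it with an action on derived categories. We also do not determine the poles of $e_{s_i}\star_u$. By analogy with \cite{BMO} they should be simple and lie on torsion translates of subtori. Stacks containing compact curves are not treated here.

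\subsection{Outline}
In \S\ref{sec:prelim} we collect facts on arcs, terminalizations and perverse sheaves. The series $x$ and $\Theta$ are defined in \S\ref{sec:sections}, and the differential equation is derived in \S\ref{sec:node}. We prove Theorem \ref{main2} in \S\ref{sec:deform}. The quantum product and the shift operator are treated in \S\ref{sec:product}. In \S\ref{sec:genus} we prove Theorem \ref{main} and give an example.

\subsection{Set-up}
We work over $\cc$. Cycles, Chow groups and sheaves have rational coefficients. Functors on sheaves are derived, and $\omega$ with a subscript denotes a dualizing complex. For a cycle $Z$ and a rational function $f$, we write $\dv_Z(f)$ for the divisor of $f$ on $Z$. We use the moduli stacks of \cite{AGV}; other conventions rescale the classes $e_g$. The transpose of $A$ is $A^{\mathsf t}$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Leaves and arcs}
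A {\em parabolic subgroup} $P\subset G$ is the stabilizer of a vector. Put $r(P)=\frac12\codim V^P$. The vectors with stabilizer $P$ map onto a symplectic leaf $X_P\subset X$ of codimension $2r(P)$. The open leaf is the smooth locus of $X$. Let $\Ell(P)$ be the set of $P$-conjugacy classes of elements $g\in P$ with $V^g=V^P$.

An arc $\gamma:\mathrm{Spec}\,\cc[[t]]\to X$ is {\em good} if its generic point maps to the smooth locus. Its {\em order} is the vanishing order of the ideal of the singular locus along it. A good arc lifts to a Puiseux series in $V$ with some monodromy $g$, and the class of $g$ is the {\em type} of $\gamma$. The series with monodromy $g$ form the vector space
$$\mathrm{Arc}_g=\prod_{f\in\qq_{\ge0}}t^f\ker(g-e^{2\pi if}).$$
The set $\cA_g$ of good arcs of type $g$ is the quotient of an open subset of $\mathrm{Arc}_g$ by the free action of the centralizer $Z(g)$, see \cite{DL}. A {\em general} arc is one whose jet of some finite order lies in a dense open subset. By \cite{IR}, a general arc of type $s_j$ lifts to an arc in $Y$ meeting $E_j$ transversally at a general point.

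\subsection{Deformation of the terminalization}\label{sec:Y}
We use the following results of Namikawa \cite[Theorem 5.5]{Na1}, \cite[Main Theorem and Remark 10]{Na2}. Restricting the universal Poisson deformation of $Y$ to a general line gives $\cc^\times$-equivariant morphisms
$$\bY\xrightarrow{\ \pi\ }\bX\longrightarrow\aaa^1_\eps ,$$
where $\eps$ has weight $2$. Here $\bX$ is a flat affine deformation of $X$. The morphism $\pi$ is projective, extends $Y\to X$, and is an isomorphism for $\eps\ne0$. The family $\bY\to\aaa^1$ is analytically locally trivial. Since $H^2(Y,\cO)=0$, the bundles $L_i$ extend equivariantly to $\bY$.

Stratify $\bY$ by the connected components $\alpha$ of the smooth parts of its iterated singular loci. They meet each fibre in unions of symplectic leaves, and $\bY$ is analytically a product along each of them \cite{Ka2}. Write $\codim\alpha=2r(\alpha)$. Let $\bW\to\bY$ be the functorial log resolution. The strata of its exceptional divisor are smooth over the strata $\alpha$.

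Consider a good arc in a fibre of $\bY$, centred at $y\in\alpha$. Its lift to $\bW$ has contact orders $\nu_k$ with the exceptional divisors, and is centred on a stratum of the exceptional divisor. Its {\em contact type} consists of $\nu$ and of the connected component, in the fibre of this stratum over $y$, that contains the centre. Put $A(\nu)=\sum\nu_kA_k$, where the $A_k$ are the log discrepancies.

\begin{lem}\label{mld}
We have $A(\nu)\ge r(\alpha)$. If $r(\alpha)>0$ then $A(\nu)\ge2$.
\end{lem}
\begin{proof}
The second claim holds because $Y$ is terminal. A nonzero $\nu$ defines a multiple of the valuation of a divisor $E$ on a smooth model of the fibre. This divisor dominates a leaf of dimension $2n-2r$, where $r=r(\alpha)$. The symplectic form is regular on the model, and by \cite{Ke} its restriction to $E$ is generically pulled back from the leaf. So, if $f$ is a local equation of $E$, the form can be written $\omega'+f\omega''$, where $(\omega')^{n-r+1}=0$ and $\omega''$ has logarithmic poles. Its $n$-th power is then $f^r$ times a logarithmic form.
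\end{proof}

Let $\mathbb V_\alpha$ be the local system on $\alpha$ whose basis is the finite set of contact types with $A(\nu)=r(\alpha)$. On the open stratum it is $\qq$. Define
\begin{equation}\label{defP}
\cP=\bigoplus_\alpha\IC(\overline\alpha,\mathbb V_\alpha)[-1].
\end{equation}

\subsection{Cycles and perverse sheaves}
Let $X'$ be a variety of dimension $d$, stratified by smooth connected strata $\alpha$ of codimension $2r(\alpha)$. A morphism $e:B\to X'$ is {\em $v$-admissible} if its fibres over each $\alpha$ have dimension at most $v-r(\alpha)-\dim\alpha$. The components of exactly this dimension in the general fibre over $\alpha$ form a basis of a local system $\mathbb U_\alpha$ on a dense open subset of $\alpha$. Put $F_B=e_!\qq[2v-d]$.

If $B$ is $v$-admissible and $B'$ is $v'$-admissible, then $B\times_{X'}B'$ has dimension at most $v+v'-d$. By the K\"unneth formula and duality, a cycle of this dimension on it is the same as a pairing $F_B\otimes F_{B'}\to\omega_{X'}$.

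\begin{lem}\label{perv}
\hfill
\begin{enumerate}
\item There is a canonical morphism $F_B\to\bigoplus_\alpha\IC(\overline\alpha,\mathbb U_\alpha)$, compatible with smooth morphisms of sources.
\item The pairing of a cycle $\Gamma$ factors through these morphisms. It is thus given by bilinear forms $\beta^\Gamma_\alpha$ on $\mathbb U_\alpha\times\mathbb U'_\alpha$. The number $\beta^\Gamma_\alpha(U,U')$ is the multiplicity along $U\times U'$ of the difference between $\Gamma$ and the cycles defined by the forms on the larger strata.
\item Suppose the pairing factors through morphisms from $F_B$ and $F_{B'}$ to a semisimple perverse sheaf $\mathcal Q$ and a pairing on $\mathcal Q$. Then $\beta^\Gamma_\alpha$ is the pull-back of the induced form on the general stalk of $\mathcal H^{-\dim\alpha}\mathcal Q$ along $\alpha$.
\end{enumerate}
\end{lem}
\begin{proof}
We use mixed Hodge modules \cite{Sa}. The stalks of $F_B$ on $\alpha$ vanish above degree $-\dim\alpha$, so $F_B\in{}^pD^{\le0}$. After a Tate twist, $F_B$ has weights at most $d$. Let $F^0$ be the weight $d$ quotient of ${}^pH^0F_B$. It is semisimple, and the vanishing of stalks shows that its supports are closures of strata. At a general point of $\alpha$, the sheaf $\mathcal H^{-\dim\alpha}F_B=\mathbb U_\alpha$ is pure of the largest possible weight. So it maps isomorphically to $\mathcal H^{-\dim\alpha}F^0$. This proves (1).

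An algebraic cycle gives a morphism of complexes of mixed Hodge modules from $F_B$ to the twisted dual of $F_{B'}$. The target lies in ${}^pD^{\ge0}$ and has weights at least $d$. This gives the factorization in (2), and the formula follows by taking stalks.

In (3), decompose $\mathcal Q$ by supports. This writes the morphism as a sum of morphisms whose images on ${}^pH^0$ are semisimple with distinct strict supports. Such a decomposition is unique, so it is the one in (2).
\end{proof}

\section{Families of sections}\label{sec:sections}

\subsection{Three families}\label{sec:families}
Let $X(m)\to\pp^1$ be the quotient of $V\otimes\cO(m)$ by $G$. Our first family is the affine scheme $S_m$ of its sections. The points $0$ and $\infty$, and sometimes a third point, are marked.

For the second family, fix a good arc $\gamma$ of type $g$ and a large integer $b$. Choose a polynomial in $\mathrm{Arc}_g$ of degree $m\gg b$ that lifts $\gamma$ modulo $t^b$ and is otherwise general. It defines a map $\sigma_\gamma:\aaa^1\to X$ which meets the singular locus at most at $t=0$.

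Embed $\bX$ in $\aaa^M\times\aaa^1_\eps$ by homogeneous coordinates $z_k$ of weights $d_k>0$. Put $\tau=1/t$ and $y_k=\tau^{md_k}z_k$. Then $\sigma_\gamma$ becomes a general arc $y^0(\tau)$ of type $g^{-1}$, whose order is bounded in terms of $G$. The condition $z\in\bX_\eps$ becomes $y\in\bX_{\eps\tau^{2m}}$. Substitute $y=y^0+\tau^ay'$, where $a$ is large in terms of $G$ and $m>a$. The equations are then linear in $y'$ modulo $\tau^{2a}$. Dividing them by powers of $\tau$, as in N\'eron smoothening, extends $\bX\times\aaa^1_t$ to an affine scheme over $\aaa^1_\eps\times\pp^1$. This scheme is smooth near $t=\infty$, and its fibre there is an affine space. We call $\infty$ the {\em end}. Let
$$B_\gamma\to\aaa^1_\eps$$
be its scheme of sections. The point $t=0$ is marked, and evaluation there gives $B_\gamma\to\bX$.

For the third family, let $\mathcal C\to\aaa^1_\eta$ be the closure of $\{tt'=\eta\}$ in $\pp^1\times\pp^1\times\aaa^1$. It has two ends, $t'=\infty$ and $t=\infty$. Given $\gamma$ and $\gamma'$, extend the product with $\bX$ over the first end as for $\gamma$, and over the second as for $\gamma'$. Let
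$$B_{\gamma\gamma'}\to\aaa^1_\eps\times\aaa^1_\eta$$
be the scheme of sections, with the node regarded as marked. Its fibre over $\eta=0$ is $B_\gamma\times_\bX B_{\gamma'}$. The function $t'$ vanishes on the second component of $\mathcal C_0$.

The targets are smooth near the ends, so $\cX$, $\bY$ and $\bW$ extend over the ends as well. A superscript $0$ denotes the locus $\eps=0$, and a superscript $*$ its complement. A section is {\em good} if it maps every generic point of the curve to the smooth locus. Its {\em special points} are the marked points and the points mapped to the singular locus.

\subsection{Locality}
Let $I$ be the ideal of the locus where $\bX\to\aaa^1$ is not smooth, and $\mathcal T$ the sheaf of relative vector fields. Fix $N_0$ so large that the fields in $I^{N_0}\mathcal T$ lift to $\bY$ and to logarithmic fields on $\bW$. For $\eps=0$ they also lift to $\cX$, because $G$ acts freely in codimension one. For $N\gg N_0$ put
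$$\fg=\mathfrak m^NI^N\mathcal T ,$$
where $\mathfrak m$ is the ideal of the marked points. Near the ends we let $\fg$ be the relative tangent sheaf. This is a sheaf of Lie algebras.

A good section $\sigma$ is {\em free} if $H^1(\sigma^*\fg)=0$. This is an open condition. Suppose $\eps=0$, and bound the number and the orders of the special points. Then $\sigma^*\fg$ modulo torsion differs by a modification of bounded length from the invariant push-forward of $V\otimes\cO(m)$ from a $G$-cover with boundedly many branch points. So $\sigma$ is free for $m\gg N$. In particular this applies to $\sigma_\gamma$.

Put $v=2n-\deg\sigma^*K$, where $K$ is the relative canonical bundle of the target. From now on $B_\gamma$ and $B_{\gamma\gamma'}$ denote the open subschemes of free sections on which $v$ takes the same value as at $\sigma_\gamma$, respectively $(\sigma_\gamma,\sigma_{\gamma'})$.

\begin{lem}\label{local}
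Let $\sigma$ be a free section in one of the three families.
\begin{enumerate}
\item Up to a smooth factor, the completion of the family at $\sigma$ is the fibre product over the $\eps$-line of Noetherian formal schemes $D_p$, one for each special point $p$. Each $D_p$ depends only on the germ of $\sigma$ at $p$. Near $p$, the universal section is pulled back from $D_p$, up to an automorphism of the target generated by $\fg$.
\item Two germs of order at most $a$ that agree modulo $t^{2b}$, with $b\gg a$, differ by an automorphism generated by $t^bI^{N_0}\mathcal T$. So they have isomorphic $D_p$.
\end{enumerate}
For $S_m$ one sets $\eps=0$. At a node, $\eta$ is a function on $D_p$.
\end{lem}
\begin{proof}
For an Artin local ring $R$, consider the deformations over $R$ of the germ at $p$. Let $\mathcal F_p(R)$ be their quotient groupoid by $\exp(\mathfrak m_R\otimes\widehat\fg_p)$, where $\widehat\fg_p$ is the completion along the fibre over $p$. Both the deformation functor and the group functor commute with fibre products, and the group functor is smooth. So $\mathcal F_p$ satisfies the Rim-Schlessinger condition. Its tangent space is finite dimensional, since $\fg$ is the whole tangent sheaf along the punctured germ. Hence $\mathcal F_p$ has a minimal versal object. Let $D_p$ be its base.

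We claim that the deformation functor of $\sigma$ is smooth over the product of the $\mathcal F_p$. Take a small extension and lifts of all the germs. The section also lifts on the complement of the special points, because this curve is affine and maps to the smooth locus. The differences on the punctured discs define a class in $H^1(\sigma^*\fg)=0$. So the lifts glue after we change the local ones by elements of $\widehat\fg_p$. This proves the claim. Any versal object is a power series extension of the minimal one \cite[Tag 06T5]{St}, which gives (1).

For (2), choose $f\in I$ and $2n$ linear coordinates $y_i$ that are \'etale on the fibres where $f\ne0$, with the order of $f$ along the germs bounded in terms of $a$. For a fixed exponent $k$, the fields $f^k\partial/\partial y_i$ lie in $I^{N_0}\mathcal T$. Write the differences of the $y_i$ on the two germs as $f^kc_i(t)$. The flow of $\sum c_i(t)f^k\partial/\partial y_i$ makes the germs agree to higher order. Iterating, we make the $y_i$ agree exactly. The germs are then equal by Hensel's lemma.
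\end{proof}

The automorphisms in the lemma lift to $\cX$, $\bY$ and $\bW$. They preserve types, contact types, and jets of low order at marked points. We always take $N$ larger than the orders of the jets under consideration.

\begin{lem}\label{dim}
Consider free sections over a smooth curve, with $\eps$ fixed and with $l$ unmarked special points.
\begin{enumerate}
\item Let $\eps=0$. The sections having type $g_p$ and value in the leaf $X_{P_p}$ at each special point $p$ are parametrized by a smooth variety of dimension
$$v+l-\sum_p\big(2r(P_p)-r(g_p)\big).$$
\item The sections whose lifts to $\bW$ have contact orders $\nu_p$ at the marked points, and meet the exceptional divisor at $l'$ further points with orders $\nu_p$, are parametrized by a smooth variety of dimension $v+l'-\sum_pA(\nu_p)$.
\end{enumerate}
In both cases the variety is smooth over the product of the corresponding spaces of jets at the points $p$.
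\end{lem}
\begin{proof}
Fix the positions of the points. The deformations are governed by the tangent bundle of $\cX$, respectively the logarithmic tangent bundle of $\bW$, modified at the points $p$. The sheaf $\sigma^*\fg$ maps generically isomorphically to this bundle, even after the jets are fixed. So $H^1$ vanishes, and Riemann-Roch gives the dimension. In (1), the type costs $r(g_p)$ and the leaf costs a further $2r(P_p)-2r(g_p)$.
\end{proof}

Note that $2r(P)-r(g)\ge r(P)$ for $g\in P$, with equality exactly for $g\in\Ell(P)$. So an unmarked special point lowers the dimension in (1), unless it has some type $s_j$ and lies over a leaf of codimension two. We call such a point a {\em reflection point}.

\subsection{Virtual cycles}
Take $S_m$ or $B^0_\gamma$. Consider genus zero twisted stable maps to the corresponding stack, of degree one over the base curve. Put a marking of class $g_a$ over each marked point $a$, and add $k$ free markings with insertion $u$. These moduli stacks are proper over the scheme of sections. Push their virtual classes forward to the fibre product, over $X$ at each $a$, of the locus of free sections with the varieties $V^{g_a}/Z(g_a)$. Summing with weights $1/k!$, we get a class $\xi$ of dimension $v-\sum r(g_a)$.

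\begin{prop}\label{virtual}
There are series $x_j\in\qq[[u]]$ and matrices $\Theta^P=(\Theta^P_{hg})_{h,g\in\Ell(P)}$ over $\qq[[u]]$, independent of the family, with the following properties.
\begin{enumerate}
\item The class $\xi$ is a sum of closures of strata. On these, all unmarked special points are reflection points. At each marked point the value lies in some $X_{P_a}$, and both $g_a$ and the type $h_a$ lie in $\Ell(P_a)$. If there are $k_j$ reflection points of type $s_j$, the multiplicity is $x^k\prod_a\Theta^{P_a}_{h_ag_a}$.
\item The matrix $\Theta^P(0)$ is diagonal and invertible, and $x(0)=0$.
\item Let $r(P)=1$, and let $h\in\Ell(P)$ be conjugate to $s_j$. Then
$$\frac{\partial x_j}{\partial u_i}=\sum_{g\in\Ell(P),\ g\sim s_i}\Theta^P_{hg},$$
where $\sim$ is conjugacy in $G$. In particular the $x_j$ are formal coordinates.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{dim}, the image of the moduli stack has dimension at most the virtual dimension, with equality only along the strata in (1). So $\xi$ is a well-defined cycle supported on their closures.

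Let $\sigma$ be a general point of such a stratum. Over an Artinian neighbourhood of $\sigma$, a stable map is determined by its section and by its restrictions over the formal discs at the special points. By Lemma \ref{local}, the moduli stack there is, up to a smooth factor, a disjoint union of products of stacks over the $D_p$. The union is over the ways of distributing the free markings.

Cut by coordinates on the stratum that are adapted to this product. The multiplicity is the virtual degree of the resulting proper stack, which is again a product. By Siebert's formula \cite[\S4]{Si}, this degree is computed from the Fulton class of the stack and the $K$-class of its virtual tangent bundle. The first is multiplicative. The second is, up to trivial summands, the sum of the contributions of the trees over the points $p$. So the multiplicity is a product of numbers depending only on the germs. By Lemmas \ref{local}(2) and \ref{dim}, these numbers have the same value on all general germs. Their exponential generating series are the $x_j$ and the $\Theta^P_{hg}$. This proves (1). Without free markings there are no trees and no reflection points, which gives (2).

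For (3), add one more free marking of class $s_i$ and record its position $t$. The same argument shows that it sits at a reflection point, whose weight $x_j$ is replaced by $\partial x_j/\partial u_i$. The position is a smooth function on the stratum. Restricting to $t=0$ gives the cycle with a marking of class $s_i$ over $0$, and we compare with (1).
\end{proof}

Forgetting the points of $V^{g_a}/Z(g_a)$ replaces $\Theta^P_{hg}$ by $\Theta_{hg}=\sum_{g'\sim g}\Theta^P_{hg'}$. The operator of the introduction is $\Theta e_g=\sum_h\Theta_{hg}e_h$, where $h$ runs over the classes of $G$ with $V^h$ conjugate to $V^g$.

\section{Degeneration to a nodal curve}\label{sec:node}

Fix a parabolic subgroup $P$ and a general point of $X_P$. For each $h\in\Ell(P)$ choose a general arc of type $h$ through this point. Write $B_h$ and $B_{hh'}$ for the corresponding families, and $v_h$ for the value of $v$ on $B_h$. By Lemma \ref{dim}(1), the morphism $B^0_h\to X$ is $v_h$-admissible. Let $U_h$ be the component of the general fibre over $X_P$ determined by the chosen section. Its general member has type $h$ at the marked point and no other special point.

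Let $Z_k\subset B^0_{hh'}$ be the closure of the locus where $\eta\ne0$ and the special points are reflection points, $k_j$ of them of type $s_j$. The function $t'$ takes finite nonzero values at these points, since they avoid the ends. Define
\begin{equation}\label{Gamma}
\Gamma(x)=\sum_kx^k\dv_{Z_k}(\eta),\qquad
\Gamma_j(x)=\sum_k\frac{x^k}{x_j}\dv_{Z_k}\Big(\prod_{p\text{ of type }s_j}t'(p)\Big).
\end{equation}
These are cycles of top dimension on $B^0_h\times_XB^0_{h'}$. They are polynomial in $x$, because $B^0_{hh'}$ has finitely many components. Using Lemma \ref{perv}, we get matrices of polynomials
$$\sN(x)_{hh'}=\beta^{\Gamma(x)}_{X_P}(U_h,U_{h'}),\qquad
\sN_j(x)_{hh'}=\beta^{\Gamma_j(x)}_{X_P}(U_h,U_{h'}).$$

\begin{prop}\label{ODE}
The matrix $\sN(0)$ is invertible. As a series in $x$, the matrix $\mathbf b=(\Theta^P)^{\mathsf t}$ satisfies
\begin{equation}\label{eq:ODE}
d\mathbf b=\mathbf b\,\sN^{-1}\sum_j\sN_j\,dx_j .
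\end{equation}
\end{prop}
\begin{proof}
Let $\mathcal Q$ be the sum, over conjugacy classes $g$, of the direct images of $\qq[\dim V^g]$ under the finite maps $V^g/Z(g)\to X$. This is a semisimple perverse sheaf. The general stalk of $\mathcal H^{-\dim X_P}\mathcal Q$ along $X_P$ has basis $\Ell(P)$. The cycles $\xi$ on $B^0_h$ define a morphism
$$\xi_h(u):F_{B_h^0}\to\mathcal Q$$
with coefficients in $\qq[[u]]$. By Proposition \ref{virtual} it sends $U_h$ to $\sum_g\Theta^P_{hg}\,g$, which is the $h$-th column of $\mathbf b$.

Now consider stable maps over the family $\mathcal C$, with free markings only. By Lemma \ref{dim}, the locus $\eta=0$ in $B^0_{hh'}$ has dimension less than the virtual dimension. So, by the proof of Proposition \ref{virtual}, the virtual class pushes forward to $\sum_kx(u)^k[Z_k]$.

The divisor of $\eta$ on the moduli stack is the sum of the boundary divisors on which a node separates the two components of $\mathcal C_0$. Apply the splitting axiom of \cite{AGV}. It shows that the pairing of $\Gamma(x(u))$ is $\kappa\circ(\xi_h\otimes\xi_{h'})$, where $\kappa$ is the orbifold Poincar\'e pairing on $\mathcal Q$.

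Add one more free marking $p$, of class $s_i$, and record its position on $\mathcal C$. As before, on the push-forward of the virtual class it sits at a reflection point, whose weight becomes $\partial_ix_j$. The divisor of $t'(p)$ is the sum of those boundary divisors above for which $p$ lies on the second side. So the pairing of $\sum_j\partial_ix_j\,\Gamma_j$ is $\kappa\circ(\xi_h\otimes\partial_i\xi_{h'})$.

Both identities hold in a Chow group of top dimension, so they are identities of cycles. By Lemma \ref{perv}(3),
$$\sN=\mathbf b^{\mathsf t}\kappa\,\mathbf b,\qquad\sum_j\sN_j\,dx_j=\mathbf b^{\mathsf t}\kappa\,d\mathbf b .$$
Here $\kappa$ is a nondegenerate form, pairing $g$ with $g^{-1}$, and $\mathbf b(0)$ is invertible. The proposition follows.
\end{proof}

\section{Solutions from the terminalization}\label{sec:deform}

We keep the notation of \S\ref{sec:node} and let $\eps$ vary. Specialization of cycles to $\eps=0$ is denoted by $\spe$.

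\subsection{Degrees}
Extend each $L_i$ over the ends so that, for $\eps=0$, its canonical section $\mathbf 1_i$ is a generator there. Extend this generator along the fibres over the ends for all $\eps$. A section with $\eps\neq0$ lifts to $\bY$, so it has a degree $d\in\zz^\rho$. The degree is locally constant.

In $B_h$ or $B_{hh'}$, let $B(d)$ be the closure of the locus of sections of degree $d$, with $\eps\ne0$ and smooth domain, that avoid the singular locus. Let $Z_k\subset B^0_h$ be defined as in \S\ref{sec:node}. By Lemma \ref{dim}, $\spe B(d)$ is a combination of components of the $Z_k$.

Let $p$ be a reflection point of type $s_j$ of a general section $\sigma\in Z_k$. A {\em branch} at $p$ is an irreducible component of $D_p$ on which generically $\eps\ne0$ and the germ avoids the singular locus. Approach $\sigma$ along a curve in $B(d)$. The limiting stable map to $Y$ is the lift of $\sigma$, with trees of rational curves attached over the reflection points. Let $\delta_p\in\zz^\rho$ be the degree of the tree over $p$, plus the local intersection numbers at $p$ of the lift with the $n_iE_i$. By Zariski's connectedness theorem, $\delta_p$ depends only on the branch. Moreover $d=\sum_p\delta_p$. Define the Laurent polynomial
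$$\chi_j(q)=\sum_{\text{branches}}(\text{multiplicity of }\eps=0)\cdot q^{\delta_p}.$$
Lemma \ref{local} gives
\begin{equation}\label{spB}
\spe\sum_dq^d[B(d)]=\sum_k\chi(q)^k[Z_k].
\end{equation}

\begin{lem}\label{dominant}
The map $\chi:T\to\cc^\rho$ is dominant.
\end{lem}
\begin{proof}
The lift of $\sigma$ lies in the smooth locus of $Y$ and is unobstructed, so it deforms with $\eps$. This branch contributes $q_j^{n_j}$ to $\chi_j$. The other exponents differ from this one by nonzero effective curve classes. So, for the weight given by a $\pi$-ample class, the initial terms of the $\chi_j$ are algebraically independent.
\end{proof}

We also need a limit formula. On $B(d)$, let $\ell$ be a rational section of $\sigma^*L_i$ whose divisor is supported at one end. Normalize it by its leading coefficient at an end. Along a curve as above, the divisor of $\ell$ on the family of stable curves is supported on that end and on the trees. Intersecting this divisor with each tree, we find:
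\begin{equation}\label{limit}
\text{away from the end, the limit of }\ell/\mathbf 1_i\text{ has divisor }-\textstyle\sum_p\delta_{p,i}\,[p].
\end{equation}

On $B^*_h\times_{\bX^*}B^*_{h'}$ consider the cycle
$$\Gamma^*(q)=\sum_dq^d\dv_{B(d)}(\eta).$$
Let $\Gamma^*_i(q)$ be obtained from it by multiplying each component by the degree $d'_i$ of $L_i$ on the second component of $\mathcal C_0$. Write $\vartheta_i=q_i\,\partial/\partial q_i$.

\begin{lem}\label{special}
We have $\spe\Gamma^*(q)=\Gamma(\chi(q))$ and $\spe\Gamma^*_i(q)=\sum_j\vartheta_i\chi_j\cdot\Gamma_j(\chi(q))$.
\end{lem}
\begin{proof}
Let $f$ be a rational function on $B(d)$ whose divisor has no component in $\eps=0$. Then $\spe\dv(f)$ is the divisor of the restriction of $f$ to $\spe B(d)$, computed on the normalization of $B(d)$. Taking $f=\eta$ and using \eqref{spB} gives the first formula.

For the second, let $\ell$ have divisor $d_i$ times the first end, and value $1$ at the second end. Let $\Phi$ be the value of $(t')^{d_i}\ell$ at the first end. It is a unit where $\eps\eta\ne0$. For $\eps\ne0$, consider the divisor of $\ell$ on $\mathcal C$. Its degree on the second component of $\mathcal C_0$ is $d'_i$, so it contains the first component with multiplicity $d'_i$. Hence $\dv\Phi=d'_i\dv\eta$ for $\eps\ne0$.

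By \eqref{limit}, the limit of $\ell/\mathbf 1_i$ at $\eps=0$ is $\prod_p\big(t/(t-t(p))\big)^{\delta_{p,i}}$. Since $tt'=\eta$, the function $\Phi$ restricts to $\pm\prod_pt'(p)^{\delta_{p,i}}$. Take $f=\Phi$ and sum over the branches.
\end{proof}

\subsection{Factorization}
Identify $\bX^*$ with $\bY^*$. By Lemmas \ref{mld} and \ref{dim}(2), the morphism $B^*_h\to\bY^*$ is $(v_h+1)$-admissible. Let $U$ be a basis element of $\mathbb U_\alpha$. By the same lemmas, its general member has no unmarked special point, and has a contact type $w(U)$ with $A(\nu)=r(\alpha)$ at the marked point. Let $d(U)$ be its degree. By Lemma \ref{perv}(1), the rule $U\mapsto q^{d(U)}w(U)$ defines a morphism
$$\ba_h(q):F_{B^*_h}\to\cP[1]|_{\bY^*},$$
which is a Laurent polynomial in $q$. Here $\cP$ is the complex \eqref{defP}.

\begin{lem}\label{factor}
There is a pairing $\kappa'$ on $\cP[1]|_{\bY^*}$, independent of $q$, $h$ and $h'$, such that the pairings of $\Gamma^*$ and $\Gamma^*_i$ are
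$$\kappa'\circ(\ba_h\otimes\ba_{h'})\qquad\text{and}\qquad\kappa'\circ(\ba_h\otimes\vartheta_i\ba_{h'}).$$
\end{lem}
\begin{proof}
The degrees are locally constant on each factor, and $d$ is their sum. So it suffices to show that, for $q=1$, the number $\beta_\alpha(U,U')$ depends only on $w(U)$ and $w(U')$. We then use these numbers to define $\kappa'$, with value zero on the pairs that do not occur.

Use Lemma \ref{perv}(2) and induction on $r(\alpha)$. By Lemma \ref{dim}, two components with the same contact type contain general members with the same jet of high order at the marked point. These have no other special points. So, by Lemma \ref{local}, the multiplicity of $\Gamma^*$ along $U\times U'$ depends only on the two contact types.

By induction, the cycles contributed by the larger strata are determined by the two evaluation maps, together with the contact types of the components over those strata. Their formation commutes with smooth morphisms. Contact types are determined by the jet of a fixed order at the marked point. At two members as above, Lemma \ref{local} gives an isomorphism of completions over this jet space, after adding smooth factors. By Artin approximation \cite{Ar} there is such an isomorphism of \'etale neighbourhoods. So the multiplicities of these cycles along $U\times U'$ also depend only on the contact types.
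\end{proof}

\subsection{The rank of the nearby cycles}
The family $\bY$ is locally trivial and $\pi$ is proper. So the nearby cycles of $\cP|_{\bX^*}$ at $\eps=0$ are $\pi_*(\cP|_Y)$. This complex is therefore perverse, and it is semisimple by the decomposition theorem. For a general point $x\in X_P$ put
$$E_P=H^{-\dim X_P}(\pi^{-1}(x),\cP).$$

\begin{lem}\label{rank}
We have $\dim E_P\le|\Ell(P)|$.
\end{lem}
\begin{proof}
Put $r=r(P)$ and $F=\pi^{-1}(x)$. We first show that
\begin{equation}\label{semismall}
\dim(F\cap\alpha)\le r-r(\alpha).
\end{equation}
Let $\delta=\dim(F\cap\alpha)$. Let $\mathcal I$ be the intersection complex of $\overline\alpha\cap Y$, normalized to be $\qq$ in degree zero on $\alpha\cap Y$. The group $H^{2\delta}_c(F\cap\alpha)$ is nonzero and has weight $2\delta$. The group $H^{2\delta-1}(F\cap(\overline\alpha\setminus\alpha),\mathcal I)$ has smaller weights, because this variety is proper. Hence $H^{2\delta}(F,\mathcal I)\ne0$. On the other hand, $\pi_*\mathcal I[2n-2r(\alpha)]$ is a sheaf of nearby cycles, so it is perverse. Thus $2\delta-2n+2r(\alpha)\le2r-2n$, which is \eqref{semismall}.

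By \eqref{semismall} and the strict support conditions on intersection complexes, the boundary strata of $\overline\alpha$ do not contribute in degree $2r-2n$. So
$$E_P=\bigoplus_\alpha H_c^{2r-2r(\alpha)}(F\cap\alpha,\mathbb V_\alpha).$$
This space has a basis indexed by pairs $(\Lambda,w)$. Here $\Lambda$ is a component of some $F\cap\alpha$ of dimension $r-r(\alpha)$, and $w$ is a monodromy orbit, over a dense open subset of $\Lambda$, of contact types with $A(\nu)=r(\alpha)$.

Given such a pair, choose a general arc $\gamma$ in $Y$ with centre on $\Lambda$ and contact type in $w$. Regard it as an arc in $X$, and consider the sections in $B^0_\gamma$ with the same description and no other special point. By Lemma \ref{dim}(2) they form a family of dimension
$$v-r(\alpha)-\codim(\Lambda,\alpha\cap Y)=v-r-\dim X_P .$$
By Lemma \ref{dim}(1), the germs of these sections include all general arcs through $x$ of some type $h\in\Ell(P)$. A general arc of type $h$ through $x$ determines $(\Lambda,w)$. So distinct pairs give distinct $h$.
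\end{proof}

Compose the natural map from $F_{B^0_h}$ to the nearby cycles of $F_{B^*_h}[-1]$ with the nearby cycles of $\ba_h$. This gives a morphism $F_{B^0_h}\to\pi_*(\cP|_Y)$. Let $\ba(q)$ be the matrix whose $h$-th column is the image of $U_h$ in $E_P$. Its entries are Laurent polynomials.

\begin{prop}\label{solution}
The matrix $\ba(q)$ is square and generically invertible. It solves the pull-back of \eqref{eq:ODE} under $x=\chi(q)$.
\end{prop}
\begin{proof}
The pairing of a specialized cycle is obtained from the pairing of the cycle by taking nearby cycles. So Lemmas \ref{special}, \ref{factor} and \ref{perv}(3) give
$$\sN(\chi)=\ba^{\mathsf t}\kappa'\ba,\qquad\sum_j\sN_j(\chi)\,d\chi_j=\ba^{\mathsf t}\kappa'\,d\ba ,$$
where $\kappa'$ is now a constant form on $E_P$. By Proposition \ref{ODE} and Lemma \ref{dominant}, $\sN(\chi)$ is generically invertible. By Lemma \ref{rank}, $\ba$ is then square and generically invertible. The two identities give the equation.
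\end{proof}

\begin{lem}\label{rankone}
Let $r(P)=1$, and for $h\in\Ell(P)$ define $j(h)$ by $h\sim s_{j(h)}$. For each $i$, the vector $(\vartheta_i\chi_{j(h)})_h$ is a constant linear combination of the rows of $\ba(q)$.
\end{lem}
\begin{proof}
By \eqref{semismall}, $\pi^{-1}(x)$ meets no stratum with $r(\alpha)\ge2$, and $Y$ is smooth in codimension two. So $\bY$ is smooth near $\pi^{-1}(x)$, and $E_P=H^2(\pi^{-1}(x))$. Near $x$, the morphism defining $\ba$ is given by the cycle $\mathcal G$ on $B^0_h\times_XY$ obtained by specializing $\sum_dq^d\,[\text{graph of evaluation on }B(d)]$.

Evaluate the $h$-th column of $\ba$ on the curve cut out by $n_iE_i$ over $x$. The result is the multiplicity of the push-forward of $\mathcal G\cdot n_iE_i$ along the divisor swept out by $U_h$. This is the divisor $t(p)=0$, where $p$ is a reflection point of type $s_{j(h)}$.

Choose a rational section $c$ of $L_i$ on $\bY$ extending $\mathbf 1_i$. On $B(d)$, the function $f=c(\sigma(0))/\ell(0)$ has the same divisor as $c(\sigma(0))$ for $\eps\ne0$. By \eqref{limit} it restricts to $\pm\prod_pt(p)^{\delta_{p,i}}$ at $\eps=0$. So the multiplicity is the sum defining $\chi_{j(h)}$, with each term multiplied by $\delta_{p,i}$. This is $\vartheta_i\chi_{j(h)}$.
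\end{proof}

\subsection{Proof of Theorem \ref{main2}}
By Proposition \ref{ODE}, each $\Theta^P$ converges near $x=0$. It continues as an invertible matrix along any path on which $\det\sN\neq0$. By Proposition \ref{virtual}(3), the functions $u_i(x)$ continue too, and remain local coordinates. Continue all of them along one path to $\chi(q)$, where $q\in T$ is general. By Proposition \ref{solution}, near $q$ we have
\begin{equation}\label{ThetaP}
\Theta^P=\ba(q)^{\mathsf t}Q_P
\end{equation}
for constant invertible matrices $Q_P$.

Let $r(P)=1$. By Lemma \ref{rankone} there are constants $c_g$ with $\vartheta_i\chi_{j(h)}=\sum_g\Theta^P_{hg}c_g$. The left side and the invertible matrix $\Theta^P$ are invariant under the normalizer of $P$. So $c_g$ depends only on the class of $g$ in $G$. Every reflection lies in exactly one such $P$. Hence Proposition \ref{virtual}(3) gives constants $c_{li}$ with
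$$\vartheta_i\chi_j=\sum_lc_{li}\,\frac{\partial x_j}{\partial u_l}\qquad\text{for all }i,j.$$
So $\vartheta_iu_l=c_{li}$, and this matrix is invertible by Lemma \ref{dominant}. In other words, $q=q_0\exp\mathsf c(u)$ for some $q_0$ and some linear isomorphism $\mathsf c$.

Substitute this expression for $q$ into $x=\chi(q)$ and into \eqref{ThetaP}. The right sides are entire functions of $u$, so the identities continue back along the path to $u=0$. \qed

\section{The quantum product and the shift operator}\label{sec:product}

\subsection{Cylinders}
Let $\mathbb T=(\cc^\times)^2$ act by scalars on $V$ and by rotation on $\pp^1$, so that the coefficient of $t^f$ in an arc has weight $\lambda+fz$. Let $\mathbb S$ be either $\mathbb T$ or a one-parameter subgroup on which $\lambda>0$ and $z\ge0$. The only fixed point of $\mathbb S$ in $S_m$ is the zero section. So invariant cycles on $S_m$ have an equivariant volume $\vol$, defined by localization.

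A {\em cylinder} $C\subset\cA_g$ is the preimage of an irreducible $\mathbb S$-invariant subvariety of $J/Z(g)$, where $J$ is a finite truncation of $\mathrm{Arc}_g$. Put $\cd C=r(g)+\codim(C,\cA_g)$. For a conjugacy class $h'$ define a cycle on $S_m$ by
$$Z(C;h')=\sum_kx^k\,[Z_k(C;h')].$$
Here $Z_k(C;h')$ is the closure of the set of sections with germ in $C$ at $0$, type $h'$ at $\infty$, exactly $k_j$ reflection points of type $s_j$, and no other special points.

We always compute modulo a fixed power $(x)^K$ of the maximal ideal, in bounded codimension, and then take $m$ large. The sections that occur lift to twisted curves with boundedly many stacky points. Those that are not good form a set of dimension at most $(2n-2)m+O(1)$, whereas $v=2n(m+1)$. Those with many special points, or with a germ of large order, have large codimension. All the others are free. So the results of \S\ref{sec:sections} apply at all the generic points we meet.

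Let $\partial C$ be the set of germs at $0$ of those limits of sections in $Z(C;h')$ in which some reflection point tends to $0$. If $C\subset C'$ then $\partial C\subset\partial C'$.

\begin{lem}\label{cyl}
\hfill
\begin{enumerate}
\item Up to any given codimension, $\partial C$ lies in a finite union of cylinders $C'$ with $\cd C'>\cd C$.
\item Let $\varphi$ be a rational eigenfunction on $C$ depending on a finite jet. Then
$$\dv_{Z(C;h')}(\varphi)=Z(\dv\varphi;h')+\sum_{C'}P_{C'}(x)\,Z(C';h'),$$
where the $C'$ lie in the cylinders of (1), and the $P_{C'}$ are polynomials without constant term.
\item Form the cycle analogous to $Z(\cA_h;h')$ with a third marked point $t$, of type $h''$. Its limit as $t\to0$ is a combination of cycles $Z(C';h')$ with coefficients in $\qq[x]$.
\end{enumerate}
The sums are finite and do not depend on $K$, $m$ or $h'$.
\end{lem}
\begin{proof}
A bound on the codimension bounds the order of the germ at $0$. Hence it bounds the number of reflection points that can tend to $0$. By Lemma \ref{local}, membership in $\partial C$ depends only on a finite jet. Every such jet is realized by a free section whose only special points are $0$ and $\infty$. So $\partial C$ can be read off from the boundaries of finitely many varieties $Z_k(C;h')$. These boundaries have smaller dimension, which proves (1).

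By Lemma \ref{local}, near a free section each of the cycles in (2) and (3) is an exterior product of cycles on the $D_p$. The factor at $0$ has polynomial coefficients. Taking the divisor of $\varphi$, or the limit as $t\to0$, affects only this factor. So at the generic points of the result, the germs away from $0$ are still general, and they keep their weights $x_j$ and $1$. The multiplicity at $0$ depends only on a finite jet there. This gives the stated form, and finiteness follows as in (1).

In (2), the local components without reflection points are those parametrizing germs in $C$. They are smooth over the jets of $C$, and so contribute $Z(\dv\varphi;h')$.
\end{proof}

Let $\langle C\rangle$ be the sequence $(\vol Z(C;h'))_{m,h'}$, taken modulo sequences that tend to zero $x$-adically as $m\to\infty$. Modulo $x$, the volume of $Z(\cA_h;h')$ is nonzero exactly when $h'$ is conjugate to $h^{-1}$. So the $\langle\cA_h\rangle$ are linearly independent over the ring of power series in $x$. Let $\cO$ be the local ring of $\qq[x]$ at the origin.

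\begin{prop}\label{reduce}
For every cylinder $C$ we have $\langle C\rangle=\sum_h\mu_h(C)\langle\cA_h\rangle$, where $\mu_h(C)$ is a polynomial in the equivariant parameters with coefficients in $\cO$.
\end{prop}
\begin{proof}
The equivariant Chow group of $J/Z(g)$ is generated by the fundamental class. The relations between invariant cycles come from eigenfunctions \cite{Br}. So Lemma \ref{cyl}(2) expresses $\langle C\rangle$ as a multiple of $\langle\cA_g\rangle$, plus a combination of elements $\langle C'\rangle$ with $\cd C'\le\cd C$ and coefficients in the ideal $(x)$. Iterating, we obtain $\mu_h(C)$ as a homogeneous polynomial whose coefficients are power series. To prove that they lie in $\cO$, we may restrict to one-parameter subgroups $\mathbb S$ and set the equivariant parameter equal to $1$.

Let $\cM$ be the $\cO$-module generated by all $\langle C'\rangle$ with $\cd C'\le\cd C$. We have just seen that $\cM=\sum_h\cO\langle\cA_h\rangle+(x)\cM$, the sum being over $h$ with $r(h)\le\cd C$. By Nakayama's lemma it suffices to show that $\cM$ is finitely generated.

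For a cylinder $\Sigma$, let $\cM(\Sigma)$ be generated by those $\langle C'\rangle$ with $C'\subset\Sigma$. We prove that it is finitely generated by descending induction on $\cd\Sigma$. Let $\Sigma'$ be a smooth projective model of the weighted projectivization of the variety of jets defining $\Sigma$. Let $\Sigma^\circ$ be a small dense open subset common to both. By induction and Lemma \ref{cyl}(1), we may work modulo the cylinders that lie in the cylinders covering $\partial\Sigma$, or lie outside $\Sigma^\circ$.

By Lemma \ref{cyl}(2) we may then replace $C'$ by any rationally equivalent cycle over $\Sigma^\circ$. Higher jets form affine bundles, up to finite stabilizers. So we may replace $C'$ by the pull-back of a cycle $Z$ on $\Sigma'$.

For each component of each $Z_k(\Sigma;h')$, choose a smooth model of its projectivization that maps to $\Sigma'$. There are countably many such maps. By the moving lemma we may put $Z$ in general position with respect to all of them and their boundaries. Each coefficient of the volume is then the integral, over these models, of the pull-back of $Z$ times a power of the hyperplane class. It depends only on the class of $Z$ in $H^*(\Sigma')$. This space is finite dimensional, which completes the induction.
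\end{proof}

\subsection{The quantum product}
Let $\sM_m(\lambda,z)$ be the matrix of volumes of the virtual cycles on $S_m$, with insertion $e_g$ at $0$ and $e_{g'}$ at $\infty$. It is invertible for large $m$. By Proposition \ref{virtual},
\begin{equation}\label{Mm}
\sM_m\equiv\Theta^{\mathsf t}\,\big(\vol Z(\cA_h;h')\big)_{h,h'}\,\Theta \pmod{(u)^K}\qquad\text{for }m\gg K.
\end{equation}
Let $\mathbb F=\cc(T)$, embedded in the fraction field of $\cc[[u]]$ by Theorem \ref{main2}. It contains the $x_j$ and the entries of $\Theta$.

\begin{prop}\label{product}
The structure constants of $\star_u$ lie in $\mathbb F[\lambda]$.
\end{prop}
\begin{proof}
Take $z=0$. Consider the virtual cycle with insertions $e_g$, $e_{g''}$, $e_{g'}$ over $0$, $t$, $\infty$. Its volume does not depend on $t$. For $t=0$, the splitting axiom identifies it with the volume for the insertions $e_g\star_ue_{g''}$ and $e_{g'}$.

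For $t\ne0$ use Proposition \ref{virtual}, pass to the limit by Lemma \ref{cyl}(3), and apply Proposition \ref{reduce}. Comparing with \eqref{Mm}, we find
$$\Theta(e_g\star_ue_{g''})=\Theta e_g\circ\Theta e_{g''}$$
for a bilinear operation $\circ$ with structure constants in $\cO[\lambda]$.
\end{proof}

\subsection{The shift operator}
Let $\sF(\lambda,z)$ be the solution of $z\,\partial_i\sF=(e_{s_i}\star_u)\sF$ with $\sF|_{u=0}=1$. Let $e^{2\pi if_1},\dots,e^{2\pi if_{2n}}$ be the eigenvalues of $g$, with $0\le f_a<1$. Put
$$\mathsf Ee_g=\prod_a(\lambda+f_az)\,e_g,\qquad \sS=\sF(\lambda,z)\,\mathsf E\,\sF(\lambda+z,z)^{-1}.$$

\begin{prop}\label{shift}
The entries of $\sS$ lie in $\mathbb F[\lambda,z]$.
\end{prop}
\begin{proof}
On $\pp^1$ we have $[\infty]-[0]=z$. Apply this relation at a free marking and use the splitting axiom. We get
$$z\,\partial_i\sM_m=-(e_{s_i}\star_u)^{\mathsf t}\,\sM_m+\sM_m\,(e_{s_i}\star_u)|_{\lambda\mapsto\lambda+mz}.$$
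At $u=0$ the spaces of sections are finite quotients of vector spaces, and comparing weights gives $\sM_{m-1}(\lambda+z,z)=\mathsf E\,\sM_m(\lambda,z)$. The differential equation then gives, for all $u$,
$$\sM_{m-1}(\lambda+z,z)=\sS^{\mathsf t}\,\sM_m(\lambda,z).$$

Multiplication by $t$ embeds $S_{m-1}$ in $S_m$ and replaces $\lambda$ by $\lambda+z$. It carries $Z(\cA_h;h')$ to $Z(t\cA_h;h')$, and $t\cA_h$ is a cylinder. By \eqref{Mm} and Proposition \ref{reduce},
$$\Theta\,\sS\,\Theta^{-1}e_h=\sum_g\mu_g(t\cA_h)\,e_g ,$$
and the right side has coefficients in $\cO[\lambda,z]$.
\end{proof}

\section{Gromov-Witten theory in all genera}\label{sec:genus}

\subsection{The $R$-matrix}
Use the basis $\lambda^{-r(g)}e_g$ of $H$, and put $w=z/\lambda$. In this basis $\star_u$ does not involve $\lambda$, and $\sF$ depends only on $w$. At $u=0$ the algebra is the centre of $\cc[G]$, so it is semisimple over $\cc[[u]]$.

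By the Givental-Teleman classification \cite{Gi}, \cite{Te}, the classes $\Omega^u_{\mathsf g,l}$ are finite sums over stable graphs. These are built from the pairing, the product $\star_u$, and a series $\sR(w)=1+\sR_1w+\cdots$ of operators on $H$. Moreover,
\begin{equation}\label{flat}
\sR(w)\,\Psi\,e^{\mathsf U/w}=\sF(w)\,\Delta(w)\,\Psi_0 .
\end{equation}
Here $\Psi$ is the matrix of normalized idempotents at $\lambda=1$, and $\mathsf U$ is the diagonal matrix of canonical coordinates vanishing at $u=0$. The matrices $\Psi_0$ and $\Delta$ are the values of $\Psi$ and $\sR$ at $u=0$. By Tseng's orbifold quantum Riemann-Roch theorem \cite{Ts}, $\Delta$ is diagonal, with entries
$$\Delta_g=\exp\Big(\sum_a\sum_{k\ge1}(-1)^k\frac{B_{k+1}(f_a)}{k(k+1)}\,w^k\Big),$$
where the $B_k$ are the Bernoulli polynomials. This is the normalized Stirling series of $\prod_a\Gamma(w^{-1}+f_a)^{-1}$.

\subsection{Proof of Theorem \ref{main}}
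By Proposition \ref{product} it suffices to show that each $\sR_k$ has entries in $\mathbb F$.

The substitution $\lambda\mapsto\lambda+z$ sends $w$ to $w^+=w/(1+w)$. Write $\lambda^{-2n}\sS$ as a matrix $\overline\sS(w)$, using the basis $(\lambda+z)^{-r(g)}e_g$ in the source and $\lambda^{-r(g)}e_g$ in the target. By Proposition \ref{shift}, its entries lie in $\mathbb F[[w]]$. Its value $\overline{\mathsf E}$ at $u=0$ has diagonal entries $(1+w)^{-r(g)}\prod_a(1+f_aw)$, and
$$\overline\sS(w)\,\sF(w^+)=\sF(w)\,\overline{\mathsf E}(w).$$
Since $\sum_af_a=r(g)$, the functional equation of the Gamma function gives
$$\overline{\mathsf E}(w)\Delta(w^+)=\phi(w)\Delta(w),\qquad\phi(w)=e^{-2n}(1+w)^{n+2n/w}\in1+w\,\qq[[w]].$$
Combining these with \eqref{flat}, we obtain
\begin{equation}\label{Req}
\overline\sS(w)\,\sR(w^+)=\phi(w)\,\sR(w)\,\mathsf y,\qquad\mathsf y=\Psi e^{-\mathsf U}\Psi^{-1}.
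\end{equation}
Setting $w=0$ shows that $\mathsf y=\overline\sS(0)$ is defined over $\mathbb F$. So \eqref{Req} is a system of linear equations over $\mathbb F$ for the $\sR_k$.

We claim that it has only one solution with constant term $1$, over any extension of $\mathbb F$ containing the entries of the $\sR_k$. If $\sR Q$ is another, then $\mathsf yQ(w^+)=Q(w)\mathsf y$. Let $Q_kw^k$ be the first nonconstant term of $Q$. Comparing coefficients gives
$$[\mathsf y,Q_k]=0,\qquad[\mathsf y,Q_{k+1}]=k\,\mathsf yQ_k .$$
The operator $\mathsf y$ is semisimple, so the kernel and the image of $[\mathsf y,\cdot\,]$ meet in zero. As $\mathsf y$ is invertible, $Q_k=0$. This proves the claim.

Now apply to the entries of $\sR$ any $\mathbb F$-linear retraction from the fraction field of $\cc[[u]]$ onto $\mathbb F$. The result is again a solution with constant term $1$, so it equals $\sR$. Hence $\sR$ is defined over $\mathbb F$. \qed

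\begin{example}
Let $V=\cc^2$ and $G=\{\pm1\}$. Then $Y=T^*\pp^1$, the divisor $E$ is the zero section, and we take $L=\cO(E)$. The deformation is $\bX=\{z_1z_2=z_3^2-\eps^2\}$.

A general arc of type $-1$ has the form $t\,(a^2,b^2,ab)$. It has two branches, of multiplicity one, according to whether $z_1$ vanishes together with $z_3-\eps$ or with $z_3+\eps$. On one of them the limit in $Y$ is the lifted arc, and $\delta=1$. On the other a copy of $E$ is attached, and $\delta=1+E^2=-1$. So
$$\chi(q)=q+q^{-1}.$$
The condition $x(0)=0$ forces $q_0=\pm i$. Scaling $u$ so that $x=u+O(u^2)$, Theorem \ref{main2} and Proposition \ref{virtual}(3) give
$$x=2\sin(u/2),\qquad\Theta_{-1,-1}=\cos(u/2).$$
The first formula is the mirror map of \cite{CCIT}. The poles of the three-point function, which is a multiple of $\lambda\tan(u/2)$ by \cite{BG}, are the zeros of the second.
\end{example}

\end{document}
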